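\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title[Kelvin's wedge for nonlinear water waves]{Kelvin's wedge, wave resistance, and absence of solitary waves for nonlinear deep water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fully nonlinear equations for steady three-dimensional gravity waves on deep water, outside an arbitrary bounded disturbance. If there are no waves upstream and the slope of the surface tends to zero at infinity, we prove that only a finite amount of energy lies outside any wedge wider than Kelvin's, whose half-angle is $\arcsin(1/3)$. The disturbance need not be small, and no rate of decay is imposed on the wake. This has consequences for wave resistance, and it rules out solitary waves which decay faster than the inverse square root of the distance, including those of infinite energy. We also treat wakes which do not decay, and waves in a canal.
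\end{abstract}

\maketitle

\section{Introduction}

Let a ship move with constant speed $c>0$ over water of infinite depth. We are interested in where the energy of its steady wake is located, and in what this implies for the drag on the ship and for waves which travel with no ship at all.

For the linearized equations the answer goes back to Kelvin \cite{kel}: the wake lies in a wedge of half-angle $\arcsin\frac13\approx19.47^\circ$, whatever the speed and shape of the ship. It is not evident that the exact equations respect this angle. Linear ship waves decay so slowly that their interactions accumulate over long distances, and some computed nonlinear wakes have an apparent angle greater than Kelvin's \cite{pmm}. In this paper we show that Kelvin's bound holds for the exact equations. The method is the one-directional Morawetz multiplier which Christiansen and Datchev \cite{cd} used for waveguides.

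Write $X=(x,y)$ for the horizontal coordinates and $z$ for the vertical one. The ship moves toward $x=+\infty$, and the coordinates move with it. Let $g>0$ be the acceleration of gravity.

\medskip
\noindent\textbf{Definition.} A \emph{steady flow} consists of a bounded Lipschitz function $\eta$ on $\R^2$ and a $C^1$ function $\phi$ on $\Omega=\{z<\eta(X)\}$ with the following properties. The velocity $\nabla\phi$ is bounded, extends continuously to $\overline\Omega$, and tends to $0$ as $z\to-\infty$ for each $X$. Outside some ball $\{|X|^2+z^2\le R_0^2\}$, we have $\Delta\phi=0$ in $\Omega$ and
\begin{equation}\label{e:bc}
\phi_z-\nabla\eta\cdot\nabla_X\phi=-c\eta_x,\qquad \tfrac12|\nabla\phi|^2-c\phi_x+g\eta=0\qquad\text{a.e. on }\partial\Omega .
\end{equation}
The flow is \emph{free} if these equations hold inside the ball as well, and \emph{trivial} if $\eta\equiv0$ and $\nabla\phi\equiv0$.
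\medskip

The ball may contain a hull, a submerged body, a source, an applied pressure, or an overturning bow wave. A solution defined only outside a bounded set is put in the above form by multiplying $\eta$ and $\phi$ by cut-off functions.

The energy per unit horizontal area is
\[
e(X)=\frac12\int_{-\infty}^{\eta(X)}|\nabla\phi|^2\,dz+\frac g2\,\eta(X)^2,
\]
which is bounded by Lemma \ref{l:rep} below. The upstream and downstream wedges of half-angle $\theta$ are
\[
\Gamma^\pm_\theta=\{X\in\R^2\colon \pm x\ge|X|\cos\theta\}.
\]
We express the absence of waves ahead of the ship by the \emph{radiation condition}
\begin{equation}\label{e:rad}
\liminf_{R\to\infty}\mu(R)=0,\qquad\text{where}\quad \mu(R)=\frac1R\int_{\Gamma^+_{\theta_0}\cap\{|X|<R\}}\eta^2\,dX .
\end{equation}
It holds with $\theta_0=\pi/2$ if, for instance, $\eta=o(|X|^{-1/2})$ in the half-plane $x>0$.

\subsection{The Kelvin wedge}

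We begin with surfaces that flatten out at infinity, at any rate.

\begin{thm}\label{t:kelvin}
Suppose that a steady flow has $\nabla\eta\to0$ as $|X|\to\infty$, and satisfies \eqref{e:rad} for some $\theta_0>\arcsin\frac13$. Then
\[
\int_{\R^2\setminus\Gamma^-_\theta}e\,dX<\infty\qquad\text{for every }\theta>\arcsin\tfrac13 .
\]
\end{thm}

By Theorem \ref{t:drag} below, the energy inside the wedge is infinite unless the drag vanishes.

A nonlinear wake might contain wave groups which never decay. To allow for this, define the limiting inclination $\beta\in[0,\pi/2)$ of a steady flow by $\tan\beta=\lim_{R\to\infty}\|\nabla\eta\|_{L^\infty(|X|>R)}$. We assume
\begin{equation}\label{e:slope}
\sin\beta<\tfrac23,
\end{equation}
and define $\theta_\beta\in(0,\pi/2)$ by
\begin{equation}\label{e:angle}
\sin\theta_\beta=\frac{1+\sin\beta}{3-2\sin\beta}.
\end{equation}
Condition \eqref{e:slope} permits inclinations up to about $41.8^\circ$. For comparison, the highest Stokes wave has inclination $30^\circ$ at its crest. Theorem \ref{t:kelvin} is contained in the case $\beta=0$ of the next result.

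\begin{thm}\label{t:wedge}
Suppose that a steady flow satisfies \eqref{e:slope}, and satisfies \eqref{e:rad} for some $\theta_0>\theta_\beta$. Then for every $\theta>\theta_\beta$ there is a constant $C$ such that, for all $R\ge1$,
\begin{equation}\label{e:main}
\int_{|X|<R}e\,dX\le CR,\qquad \int_{\{|X|>R\}\setminus\Gamma^-_\theta}e\,dX\le CR^{-1/3}.
\end{equation}
\end{thm}

\subsection{Wave resistance and absence of solitary waves}

Let $k_1,k_2,k_3,k_{12}$ be the integrals over $-\infty<z<\eta(X)$ of $\phi_x^2,\phi_y^2,\phi_z^2,\phi_x\phi_y$ respectively, and put
\[
j=(j_1,j_2)=(e-k_1,\,-k_{12}).
\]
Conservation of mass and of horizontal momentum makes $j$ divergence free away from the ship (Lemma \ref{l:mom}). The \emph{wave resistance} is its flux
\[
D=\int j\cdot\nabla f\,dX,\qquad f\in C_c^\infty(\R^2),\quad f=1\text{ near }\{|X|\le R_0\}.
\]
For an impermeable body this is the drag exerted by the water.

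\begin{thm}\label{t:drag}
Under the assumptions of Theorem \ref{t:wedge}, let $\theta\in(\theta_\beta,\pi/2)$ and $\mathcal T_R=\Gamma_\theta^-\cap\{x>-R\}$. Then $D\ge0$ and
\begin{equation}\label{e:drag}
D\le\liminf_{R\to\infty}\frac1R\int_{\mathcal T_R}e\le\limsup_{R\to\infty}\frac1R\int_{\mathcal T_R}e\le\frac{4-\sin\beta}{2-3\sin\beta}\,D .
\end{equation}
We have $D=0$ if and only if $\int_{\R^2}e<\infty$. If $\beta=0$, then
\begin{equation}\label{e:havelock}
D=\lim_{R\to\infty}\frac1R\int_{\mathcal T_R}(k_1+2k_2).
\end{equation}
\end{thm}

Formula \eqref{e:havelock} is a nonlinear counterpart of Havelock's expression for the resistance in terms of the far field \cite{hav}.

A free flow has $D=0$. This leads to an analogue of Rellich's lower bound \cite{rel} for solutions of the Helmholtz equation.

\begin{thm}\label{t:rellich}
Suppose that a nontrivial free flow satisfies \eqref{e:slope}. Then, for every $\theta>\theta_\beta$ and for both signs,
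\[
\liminf_{R\to\infty}\frac1R\int_{\Gamma^\pm_\theta\cap\{|X|<R\}}\eta^2\,dX>0 .
\]
In particular, a free flow satisfying \eqref{e:slope} is trivial if $\eta=o(|X|^{-1/2})$ or if $\eta\in L^4(\R^2)$.
\end{thm}

Our last result concerns flows which are periodic across the stream. By reflection, these include flows in a deep canal with vertical walls. Here no rate of decay is needed.

\begin{thm}\label{t:canal}
Suppose that a free flow satisfies \eqref{e:slope}, and that $\eta$ and $\nabla\phi$ are periodic in $y$ with period $\ell$. If $\eta\to0$ as $x\to+\infty$, then the flow is trivial.
\end{thm}

These theorems describe all flows satisfying their hypotheses, and we do not construct any. In particular we do not prove that exact wakes with $D>0$ exist; for computations see \cite{forbes,pmm}. For the linearized equations, the angle in Theorem \ref{t:kelvin} is attained by the wake of a point disturbance. The exponents $\frac12$ and $4$ in Theorem \ref{t:rellich} are also optimal for those equations, because a smooth superposition of plane waves over a curved arc of $\{c^2\xi_1^2=g|\xi|\}$ is $O(|X|^{-1/2})$. We do not prove optimality for the nonlinear equations, and we do not treat finite depth.

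\subsection{Background and context}

The linear theory of ship waves is developed in \cite{kel,hav,urs,kmv}. Their amplitude is of order $|X|^{-1/2}$ inside the wedge and $|X|^{-1/3}$ along its edges. The largest waves can lie well inside the wedge \cite{rm,dbr}. Newman \cite{new} found that the third order perturbation expansion breaks down near the edges, and Akylas \cite{aky} studied that region with a modulation equation. Pethiyagoda, McCue, and Moroney \cite{pmm} found numerically that nonlinearity can push the apparent angle beyond Kelvin's. Theorem \ref{t:kelvin} shows that, as far as energy is concerned, such widening cannot persist to infinity in a wake whose slope decays. We know of no earlier proof of confinement to any wedge for the exact equations.

It has been conjectured that there are no solitary gravity waves on deep water; see \cite{whe}. In two dimensions this was proved by Hur \cite{hur} and, without an assumed decay rate, by Ifrim and Tataru \cite{it}. In three dimensions Craig \cite{craig} excluded waves of one sign, and Wheeler \cite{whe} obtained constraints under algebraic decay assumptions. The closest earlier result is the recent theorem of Lokharu and Nilsson \cite{ln}, who exclude fully localized waves with no sign condition, in finite and infinite depth. They combine an anisotropic integral identity, related to those of de Bouard and Saut \cite{dbs}, with an identity for the total kinetic energy, so theirs is an argument about waves of finite energy. In deep water, Theorem \ref{t:rellich} lowers the required decay from the finite energy threshold $|X|^{-1}$ to $|X|^{-1/2}$, and requires it in only one wedge. The last step of its proof, from finite energy to triviality, is their idea; we carry it out in our regularity class for completeness.

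Our main estimate follows the plan of \cite{cd}, which builds on Morawetz \cite{mor}. That plan has three parts: a multiplier $w\partial_x$ with $w$ bounded and increasing in $x$, auxiliary multipliers in the transverse variable, and a Poincar\'e type inequality for the undifferentiated terms. It suits a nonlinear problem because the equations are invariant under translation in $x$. The identity for $w\partial_x$ is therefore exact and every term in it contains a derivative of $w$, so there is no error from the slow decay of the waves.

The identities themselves have known relatives. The density $j_1$ corresponds to the flow force of Benjamin and Lighthill \cite{bl}. The first estimate in Lemma \ref{l:null} localizes the virial identity for water waves \cite{bo,az}. The second is related to Friedrichs' inequality for conjugate harmonic functions \cite{fri,hp}. Weighted momentum identities were used by Alazard, Ifrim, and Tataru \cite{ait} to prove a Morawetz inequality for small time-dependent waves in two dimensions.

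The angle arises as follows. When $\beta=0$, the auxiliary multipliers show that on average half of the energy is kinetic, and half of the kinetic energy is horizontal. Thus $e$ may be replaced by $2(k_1+k_2)$, and $j_1$ by $k_1+2k_2$. Now $k_1+2k_2\ge\sqrt8\,|j_2|$, and $\sqrt8$ is the cotangent of Kelvin's angle.

\subsection{Outline}
Section \ref{s:prelim} fixes notation and represents the flow below the surface layer. Section \ref{s:ibp} contains the multiplier identities. Theorems \ref{t:kelvin} and \ref{t:wedge} are proved in Section \ref{s:wedge}, Theorem \ref{t:drag} in Section \ref{s:drag}, and Theorems \ref{t:rellich} and \ref{t:canal} in Section \ref{s:sol}.

\section{Preliminaries and notation}\label{s:prelim}

Fix a steady flow and put $b=1+R_0+\sup|\eta|$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the flow, on fixed angles, and on fixed cut-offs, but not on the scales $r,\rho,R$. Integrals with no indicated domain are over $\R^2$. We write
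\[
k=k_1+k_2+k_3,\qquad E(r)=\int_{|X|<r}e,
\]
so that $e=\frac12(k+g\eta^2)$ and $|j_1|,|j_2|\le e$. Fix $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and $\chi_0\in C_c^\infty(\R^2)$ equal to $1$ near $\{|X|\le R_0\}$.

The function $\psi(X)=\phi(X,\eta(X))$ is Lipschitz, with $\nabla\psi=\nabla_X\phi+\phi_z\nabla\eta$ a.e. Wherever $\phi$ is harmonic, the fields $\nabla\phi$ and
\[
T^i=\phi_i\nabla\phi-\tfrac12|\nabla\phi|^2\mathbf e_i,\qquad i\in\{x,y,z\},
\]
are divergence free. Let $\nu=(-\nabla\eta,1)$. By \eqref{e:bc}, on the part of $\partial\Omega$ where $|X|>R_0$,
\begin{equation}\label{e:normal}
\begin{aligned}
\nabla\phi\cdot\nu&=-c\eta_x, & T^x\cdot\nu&=-g\eta\eta_x,\\
T^z\cdot\nu&=g\eta-c\psi_x,\qquad & T^y\cdot\nu&=c(\psi_x\eta_y-\psi_y\eta_x)-g\eta\eta_y .
\end{aligned}
\end{equation}
If $V$ is one of these four fields, and $\zeta$ is Lipschitz on $\overline\Omega$ with compact support in $\{|X|>R_0\}$, then
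\begin{equation}\label{e:green}
\int_\Omega V\cdot\nabla\zeta=\int(\zeta\,V\cdot\nu)\big|_{z=\eta(X)}\,dX .
\end{equation}
To see this, use the divergence theorem in $\{z<\eta-\varepsilon\}$ and let $\varepsilon\downarrow0$. For a free flow the restriction to $\{|X|>R_0\}$ is unnecessary, here and in all consequences of \eqref{e:green}.

For $z<-b$ we write $t=-b-z$. Define
\[
\mathcal K(X,z)=-\frac{X}{2\pi(|X|^2+t^2)^{3/2}},\qquad F(X)=\int_{-b}^{\eta(X)}\nabla_X\phi\,dz-(c\eta(X),0).
\]

\begin{lem}\label{l:rep}
There is a vector field $G$ on $\R^2$ with $|G-F|\lesssim(1+|X|)^{-1}$ such that
\begin{equation}\label{e:rep}
\nabla\phi(X,z)=\int\nabla_{X,z}\big[\mathcal K(X-X',z)\cdot G(X')\big]\,dX',\qquad z<-b .
\end{equation}
Consequently $|\nabla\phi|\lesssim(1+|z|)^{-1}$, the density $e$ is bounded, and $|G|^2\lesssim e+(1+|X|)^{-2}$.
\end{lem}

\begin{proof}
The divergence theorem in $\{-b<z<\eta\}$ and the first equation of \eqref{e:normal} give $\phi_z(\cdot,-b)=\dv F$ in $\{|X|>R_0\}$, in the sense of distributions. Set
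\[
G=(1-\chi_0)F+\frac{X}{2\pi|X|^2}*\big(\chi_0\,\phi_z(\cdot,-b)+F\cdot\nabla\chi_0\big).
\]
Then $G$ is bounded, $|G-F|\lesssim(1+|X|)^{-1}$, and $\phi_z(\cdot,-b)=\dv G$ on $\R^2$.

In $\{z\le-b\}$ the function $\phi_z$ is bounded and harmonic. Hence it equals $P_t*\dv G$, where $P_t\in W^{1,1}(\R^2)$ is the Poisson kernel. Since $\partial_z\mathcal K=\nabla_XP_t$, this is the vertical component of \eqref{e:rep}. The difference of the two sides of \eqref{e:rep} is thus curl free with no vertical component, so it is independent of $z$. The right side is $O(1/t)$ because $|\nabla\mathcal K|\lesssim(|X|+t)^{-3}$. Letting $z\to-\infty$ shows that the difference is zero. The remaining claims follow from the bound $O(1/t)$ and from $|F|^2\lesssim e$.
\end{proof}

Since $|T^i|\lesssim(1+|z|)^{-2}$, formula \eqref{e:green} with $V=T^i$ also holds for $\zeta=\zeta(X)\in C_c^\infty(\{|X|>R_0\})$. Indeed, we can apply it to $\zeta(X)\chi(z/L)$ and let $L\to\infty$.

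Errors will be measured by
\[
N(r)=\int(e+|G|^2)\,(1+|X|/r)^{-5/2}\,dX,\qquad r\ge1 .
\]
This function is nondecreasing, with $N(2r)\le2^{5/2}N(r)$ and $N(r)\lesssim r^2$. A dyadic decomposition and Lemma \ref{l:rep} show that, for $0<p\le2$,
\begin{equation}\label{e:EN}
E(r)\lesssim r^p\text{ for all }r\ge1\quad\Longrightarrow\quad N(r)\lesssim r^p\text{ for all }r\ge1 .
\end{equation}

\section{Integration by parts identities}\label{s:ibp}

The first identity comes from the multiplier $f\partial_x$.

\begin{lem}\label{l:mom}
The number $D$ is well defined, and
\begin{equation}\label{e:mom}
\int j\cdot\nabla f=D\,f(0)
\end{equation}
for every $f\in C_c^\infty(\R^2)$ which is constant near $\{|X|\le R_0\}$. For a free flow, $D=0$ and \eqref{e:mom} holds for all $f\in C_c^\infty(\R^2)$.
\end{lem}

\begin{proof}
Suppose that $f$ vanishes near $\{|X|\le R_0\}$, or that the flow is free. Then \eqref{e:green} with $V=T^x$ and $\zeta=f$ reads
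\[
\int\big((k_1-\tfrac12k)f_x+k_{12}f_y\big)=\frac g2\int\eta^2f_x,
\]
that is, $\int j\cdot\nabla f=0$. The rest follows by linearity.
\end{proof}

To make use of \eqref{e:mom} we need a lower bound for $j_1$. Its proof produces terms in which $\phi$ is undifferentiated, and terms weighted by the depth. We estimate these first.

Let $Q\subset\R^2$ be a disc with center $X_Q$ and radius $r\ge2b$, and let $2Q$ and $4Q$ be its concentric dilates. Put $\zeta_Q(X)=\chi(|X-X_Q|/4r)$, and define
\begin{gather*}
m_Q(z)=\sup_{X\in Q}\Big|\int\nabla_{X,z}\big[\mathcal K(X-X',z)\cdot G(X')\big](1-\zeta_Q(X'))\,dX'\Big|,\qquad z<-b,\\
M(Q)=\int_{4Q}(e+|G|^2)+r^4\sup_{z<-b}m_Q(z)^2+r^3\int_{-\infty}^{-b}m_Q(z)^2\,dz .
\end{gather*}

\begin{lem}\label{l:poinc}
There is a constant $\lambda=\lambda_Q$ such that
\begin{align}
\int_Q\int_{-\infty}^\eta\min(1+|z|,r)\,|\nabla\phi|^2\,dz\,dX&\lesssim M(Q),\label{e:p1}\\
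\sup_{-r\le z\le-b}\int_Q|\phi-\lambda|^2\,dX+\int_Q\sup_{-b\le z\le\eta}|\phi-\lambda|^2\,dX&\lesssim M(Q).\label{e:p2}
\end{align}
If $|X_Q|\lesssim r$, then
\begin{equation}\label{e:MN}
M(Q)\lesssim N(r).
\end{equation}
\end{lem}

\begin{proof}
In $\{z<-b\}$ write $\phi=u+v$, where $u=\int\mathcal K(X-X',z)\cdot(\zeta_QG)(X')\,dX'$. The Fourier transform of $u$ in $X$ is $ie^{-t|\xi|}|\xi|^{-1}\xi\cdot\widehat{\zeta_QG}$. By Plancherel's theorem,
\[
\sup_{t>0}\int|u|^2\,dX+\int_0^\infty\!\!\int t\,|\nabla u|^2\,dX\,dt\lesssim\int_{4Q}|G|^2 .
\]
By \eqref{e:rep}, $|\nabla v|\le m_Q(z)$ when $X\in Q$. These two bounds give \eqref{e:p1} in the region $z<-b-1$, where $1+|z|\lesssim t$. The remaining region contributes $O(\int_Qe)$.

The oscillation of $v$ on $Q\times[-r,-b)$ is at most $3r\sup m_Q$. Taking $\lambda$ to be any value of $v$ on this set bounds the first term of \eqref{e:p2}, the endpoint $z=-b$ being included by continuity. For the second term, use $|\phi(X,z)-\phi(X,-b)|^2\lesssim e(X)$ for $-b\le z\le\eta(X)$.

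Finally, suppose $|X_Q|\lesssim r$. Then $|X-X'|\gtrsim r+|X'|$ for $X\in Q$ and $X'\notin2Q$, and so $m_Q(z)\lesssim\int(r+t+|X'|)^{-3}|G|\,dX'$. By the inequalities of Minkowski and Cauchy--Schwarz,
\[
r\sup m_Q^2+\int m_Q^2\,dz\lesssim\Big(\int(r+|X'|)^{-5/2}|G|\,dX'\Big)^2\lesssim r^{-3}N(r),
\]
which proves \eqref{e:MN}.
\end{proof}

We now use multipliers in the vertical direction to show that the densities
\[
n_1=g\eta^2-\tfrac12k-k_3,\qquad n_2=k_1+k_2-k_3+2\int_{-\infty}^\eta\phi_z\,\nabla\eta\cdot\nabla_X\phi\,dz
\]
have small averages.

\begin{lem}\label{l:null}
Let $Q$ be a disc of radius $r\ge2b$. Let $a\in C_c^\infty(Q\cap\{|X|>R_0\})$ satisfy $|\partial^\alpha a|\lesssim r^{-|\alpha|}$ for $|\alpha|\le2$. Then
\[
\Big|\int a\,n_1\Big|\lesssim\frac{M(Q)}r,\qquad\Big|\int a\,n_2\Big|\lesssim\frac{M(Q)}r .
\]
For a free flow the same holds with $a\in C_c^\infty(Q)$.
\end{lem}

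\begin{proof}
Let $\tilde a=a(X)\chi(z/r)$, which equals $a$ for $|z|\le b$. Apply \eqref{e:green} with $V=T^z$, first to $\zeta=z\tilde a$ and then to $\zeta=(z-\eta)\tilde a$. This gives
\begin{align}
\int a\eta(g\eta-c\psi_x)&=\int_\Omega\tilde a\big(\phi_z^2-\tfrac12|\nabla\phi|^2\big)+\int_\Omega z\,T^z\cdot\nabla\tilde a,\label{e:i1}\\
0&=\int_\Omega\tilde a\big(\phi_z^2-\tfrac12|\nabla\phi|^2-\phi_z\nabla\eta\cdot\nabla_X\phi\big)+\int_\Omega(z-\eta)\,T^z\cdot\nabla\tilde a .\label{e:i2}
\end{align}
Next take $V=\nabla\phi$ and $\zeta=(\phi-\lambda)\tilde a$, and integrate by parts in $x$ in the boundary term:
\begin{equation}\label{e:i3}
c\int a\eta\psi_x=\int_\Omega\tilde a|\nabla\phi|^2+\int_\Omega(\phi-\lambda)\nabla\phi\cdot\nabla\tilde a-c\int a_x\eta(\psi-\lambda).
\end{equation}

In $\Omega$ we have
\[
|a-\tilde a|+(1+|z|)|\nabla\tilde a|\lesssim r^{-1}\min(1+|z|,r).
\]
By \eqref{e:p1}, the last terms of \eqref{e:i1} and \eqref{e:i2} are therefore $O(M(Q)/r)$. With the same error we may replace $\tilde a$ by $a$ in the first term on the right of each of \eqref{e:i1}--\eqref{e:i3}. Then \eqref{e:i2} becomes the claim for $n_2$.

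The last term of \eqref{e:i3} is $O(M(Q)/r)$ by \eqref{e:p2} and Cauchy--Schwarz, and so is the part of the middle term over $\{z>-b\}$. Since $\partial_z\tilde a=0$ at $z=-b$, the other part of the middle term equals
\[
-\frac12\int_{\{-r<z<-b\}}(\phi-\lambda)^2\,\Delta\tilde a .
\]
This is $O(M(Q)/r)$ by \eqref{e:p2}, because $|\Delta\tilde a|\lesssim r^{-2}$. Adding \eqref{e:i1} and \eqref{e:i3} now gives the claim for $n_1$.
\end{proof}

From the definition of $n_1$ we have
\begin{equation}\label{e:en1}
e=\tfrac34(k_1+k_2)+\tfrac54k_3+\tfrac12n_1,\qquad e\le\tfrac32g\eta^2-n_1 .
\end{equation}
The next lemma says that, up to multiples of $n_1$ and $n_2$, the vector $j$ lies in a wedge. It plays the part of the geometric sign condition in \cite{cd}.

\begin{lem}\label{l:cone}
Assume \eqref{e:slope}. Let $\theta_\beta<\theta\le\pi/2$ and
\[
0<\delta<1-\frac{1+\csc\theta}{1+\csc\theta_\beta}.
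\]
Then there is a linear combination $n$ of $n_1$ and $n_2$, with constant coefficients, such that
\begin{equation}\label{e:cone}
j_1-|j_2|\cot\theta\ge\delta e-n\qquad\text{a.e. outside a bounded set.}
\end{equation}
\end{lem}

\begin{proof}
Let $\beta<\beta'<\pi/2$ and $s=\sin\beta'$. Outside a bounded set $|\nabla\eta|\le\tan\beta'$ a.e., and there
\[
2|\phi_z\nabla\eta\cdot\nabla_X\phi|\le\frac s{1+s}|\nabla_X\phi|^2+\frac s{1-s}\phi_z^2 .
\]
Hence $n_2\ge(k_1+k_2)/(1+s)-k_3/(1-s)$. Substituting the resulting lower bound for $k_3$ into \eqref{e:en1} gives
\[
\frac{4-s}{1+s}\cdot\frac{k_1+k_2}2\le e-\tfrac12n_1+\tfrac54(1-s)n_2 .
\]
The quadratic forms $p^2\pm pq\cot\theta$ have largest eigenvalue $(1+\csc\theta)/2$. Therefore
\[
j_1-|j_2|\cot\theta\ge e-(1+\csc\theta)\,\frac{k_1+k_2}2 .
\]
By \eqref{e:angle}, $(4-s)/(1+s)\to1+\csc\theta_\beta$ as $\beta'\downarrow\beta$. Combining the last two displays, with $\beta'$ close to $\beta$, proves \eqref{e:cone}.
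\end{proof}

\section{Confinement to the wedge}\label{s:wedge}

In this section the assumptions of Theorem \ref{t:wedge} are in force. Fix angles
\[
\theta_\beta<\theta_1<\theta_2<\theta_3<\min(\theta_0,\pi/2).
\]
We need bounded weights which increase in all directions of $\Gamma^+_{\theta_1}$ and are constant near the ship.

\begin{lem}\label{l:w}
Let $S\subset\R^2\setminus\{0\}$ be compact. There is a smooth function $w\ge0$ on $\R^2$ such that:
\begin{itemize}
\item $|\partial^\alpha w|\lesssim(1+|X|)^{-|\alpha|}$ for each $\alpha$.
\item $|w_y|\le w_x\cot\theta_1$ everywhere, and $w_x\ge1$ on $S$.
\item $w$ is constant near $0$, and is supported in a translate of $\Gamma^+_{\theta_2}$.
\item If $S$ is disjoint from $\Gamma^-_{\theta_2}$, then so is $\supp w$; in particular $w(0)=0$.
\end{itemize}
\end{lem}

\begin{proof}
By compactness, and by taking positive linear combinations, it suffices to treat one point $P=(x_P,y_P)\ne0$, with $w_x(P)>0$ in place of $w_x\ge1$.

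Let $H$ be smooth, equal to $0$ on $(-\infty,\cot\theta_2]$ and to $1$ on $[\cot\theta_1,\infty)$, with $H'>0$ in between. Put
\[
W(x,y)=H\big(x/\sqrt{1+y^2}\big).
\]
This function has the first property, is supported in $\Gamma^+_{\theta_2}$, and satisfies $|W_y|\le W_x\cot\theta_1$.

If $P\notin\Gamma^-_{\theta_2}$, fix $\kappa\in(\cot\theta_2,\cot\theta_1)$. Choose $\varepsilon>0$ so small that $P'=P-(\varepsilon\kappa,0)\notin\Gamma^-_{\theta_2}$, and let $w=W((X-P')/\varepsilon)$. Then $w_x(P)>0$. The support of $w$ lies in $P'+\Gamma^+_{\theta_2}$, which misses $\Gamma^-_{\theta_2}$ because $\Gamma^-_{\theta_2}=-\Gamma^+_{\theta_2}$ is a convex cone.

If $P\in\Gamma^-_{\theta_2}$, then $x_P<0$. Let $w=h(x)W(x+L,y)$, where $h\ge0$ is nondecreasing, $h'\in C_c^\infty((-\infty,0))$, and $h'(x_P)>0$. Take $L$ so large that $W(x+L,y)=1$ near $0$ and near $P$. Outside a compact set $w$ is a constant multiple of $W(x+L,y)$, and the required properties follow.
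\end{proof}

Cover $\R^2\setminus\{0\}$ by discs $Q$ of radius $r_Q=\varepsilon_0|X_Q|$, with a bounded number of centers in each dyadic annulus. Choose the cover so that there is a partition of unity $\{\omega_Q\}$ with $\omega_Q\in C_c^\infty(Q)$ and $|\partial^\alpha\omega_Q|\lesssim r_Q^{-|\alpha|}$. We take $\varepsilon_0<1/8$ so small that
\begin{equation}\label{e:whit}
Q\not\subset\Gamma^-_{\theta_2}\quad\Longrightarrow\quad4Q\cap\Gamma^-_{\theta_1}=\emptyset .
\end{equation}
The following is our Morawetz estimate.

\begin{lem}\label{l:mor}
Let $S$ and $w$ be as in Lemma \ref{l:w}. There are $\rho_0\ge1$ and $C_0\ge2$ such that, for $\rho\ge\rho_0$ and $R\ge C_0\rho$,
\begin{equation}\label{e:mor}
\frac1\rho\int_{\rho S}e\lesssim|D|\,w(0)+\mu(R)+\frac{N(R)}{R^2}+\sum_Q\frac{M(Q)}{r_Q^2}.
\end{equation}
The sum is over the discs of the cover which meet $\{|X|\le R\}\cap(\rho\supp w_x)$. In particular,
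\begin{equation}\label{e:mor2}
\frac1\rho\int_{\rho S}e\lesssim|D|\,w(0)+\mu(R)+\int_\rho^R\frac{N(r)}{r^3}\,dr .
\end{equation}
\end{lem}

\begin{proof}
Put
\[
f(X)=w(X/\rho)\,\chi(2|X|/R),\qquad a(X)=\rho^{-1}w_x(X/\rho)\,\chi(2|X|/R).
\]
Take $\delta$ and $n$ from Lemma \ref{l:cone} with $\theta=\theta_1$. We have $|X|\gtrsim\rho$ on $\supp a$. So, if $\rho_0$ is large, then \eqref{e:cone} holds on $\supp a$, the function $f$ is admissible in \eqref{e:mom}, and all discs in the sum have radius at least $2b$ and lie in $\{|X|>R_0\}$. If $C_0$ is large, then $a\ge1/\rho$ on $\rho S$, and the term of $\nabla f$ in which $\chi$ is differentiated is supported in
\[
A_R=\Gamma^+_{\theta_3}\cap\{R/4\le|X|\le R/2\}.
\]
Now \eqref{e:mom} and the second property of $w$ give
\[
D\,w(0)\ge\int a\,(j_1-|j_2|\cot\theta_1)-\frac CR\int_{A_R}e\ge\frac\delta\rho\int_{\rho S}e-\int a\,n-\frac CR\int_{A_R}e .
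\]

Since $|\partial^\alpha a|\lesssim|X|^{-1-|\alpha|}$, Lemma \ref{l:null} applies to each $r_Q\omega_Qa$. Hence $|\int an|\lesssim\sum_Qr_Q^{-2}M(Q)$.

For the last term, fix a smooth $a_0\ge0$ which equals $1$ on $A_1$ and is compactly supported in the interior of $\Gamma^+_{\theta_0}\cap\{\frac18<|X|<1\}$. By the inequality in \eqref{e:en1}, Lemma \ref{l:null}, and \eqref{e:MN},
\[
\int_{A_R}e\le\int a_0(X/R)\big(\tfrac32g\eta^2-n_1\big)\lesssim R\mu(R)+\frac{N(R)}R .
\]
This proves \eqref{e:mor}. To deduce \eqref{e:mor2}, use \eqref{e:MN} and the fact that $N$ is nondecreasing and doubling.
\end{proof}

The estimate \eqref{e:mor2} will show that the energy outside the wedge grows at most logarithmically. To remove the logarithm we use cancellation in $G$.

\begin{lem}\label{l:mean}
Suppose that $E(r)\lesssim r$ for $r\ge1$. If $Q$ is a disc of radius $r\ge2b$ with $|X_Q|\lesssim r$, then
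\[
M(Q)\lesssim\int_{4Q}e+r^{2/3}.
\]
\end{lem}

\begin{proof}
We first claim that, if $\zeta\in C_c^\infty(\{|X|<r\})$ satisfies $|\zeta|+r|\nabla\zeta|\lesssim1$, then
\begin{equation}\label{e:mean}
\Big|\int\zeta G\Big|\lesssim r^{4/3}.
\end{equation}
The contribution of $G-F$ is $O(r)$, so it is enough to estimate the two terms of $F$. Take $\lambda$ from Lemma \ref{l:poinc} for the disc $\{|X|<r\}$. By \eqref{e:EN} and \eqref{e:MN}, the right side of \eqref{e:p2} for this disc is $O(r)$.

Let $\zeta_1=(1-\chi_0)\zeta$, so that $\int|\nabla\zeta_1|^2+\int|\nabla\zeta_1|\,e\lesssim1$. By \eqref{e:green} with $V=T^z$,
\[
g\int\zeta_1\eta=\int_\Omega T^z\cdot\nabla\zeta_1-c\int(\psi-\lambda)\,\partial_x\zeta_1=O(r^{1/2}).
\]
Hence $\int\zeta\eta=O(r^{1/2})$.

For the other term of $F$, put $\varepsilon=r^{-1/3}$ and $\tilde\eta=\min(\eta,-\varepsilon)$. Then
\[
\int_{-b}^\eta\nabla_X\phi\,dz=\nabla_X\int_{-b}^{\tilde\eta}(\phi-\lambda)\,dz-\big(\phi(X,\tilde\eta)-\lambda\big)\nabla\tilde\eta+\int_{\tilde\eta}^\eta\nabla_X\phi\,dz .
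\]
Integrate against $\zeta$. The first term contributes $O(r^{1/2})$, after an integration by parts. In the second, $\nabla\tilde\eta$ is bounded and vanishes a.e. outside $\{\eta<-\varepsilon\}$. That set meets $\{|X|<r\}$ in area $O(r\varepsilon^{-2})$, so by Cauchy--Schwarz and \eqref{e:p2} the second term contributes $O(r/\varepsilon)=O(r^{4/3})$. In the third term we integrate over a region of volume at most
\[
\int_{|X|<r}(\varepsilon+|\eta|)\lesssim\varepsilon r^2+r^{3/2}\lesssim r^{5/3}.
\]
It therefore contributes $O(r^{5/6}E(r)^{1/2})=O(r^{4/3})$. This proves \eqref{e:mean}.

Now let $X\in Q$. As a function of $X'$, the kernel $\nabla\mathcal K(X-X',z)(1-\zeta_Q(X'))$ is $O((r+t+|X'|)^{-3})$. Its gradient obeys the same bound with an extra factor $(r+|X'|)^{-1}$. Decompose it smoothly into pieces on which $r+|X'|$ is comparable to $2^ir$, and apply \eqref{e:mean} at these scales. We obtain
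\[
m_Q(z)\lesssim\sum_{i\ge0}(t+2^ir)^{-3}(2^ir)^{4/3}\lesssim(r+t)^{-5/3}.
\]
Thus the last two terms in the definition of $M(Q)$ are $O(r^{2/3})$. The first is $O(\int_{4Q}e+\log r)$ by Lemma \ref{l:rep}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:kelvin} and \ref{t:wedge}]
By \eqref{e:rad}, there is a sequence $R_i\to\infty$ with $\mu(R_i)\le1$ and $\mu(R_i)\to0$.

We begin with the first bound in \eqref{e:main}. Let $R=R_i$ be large, and set
\[
\Lambda=\sup_{1\le\rho\le R/C_0}E(\rho)/\rho<\infty .
\]
Split the integral defining $N(r)$ at $|X|=R/C_0$, and use the boundedness of $e$ in the outer part. This gives
\[
N(r)\lesssim(1+\Lambda)r+r^{5/2}R^{-1/2},\qquad r\ge1 .
\]
Inserting this in \eqref{e:mor2} with $S=\{1\le|X|\le2\}$, we get
\[
E(2\rho)-E(\rho)\lesssim\rho+\Lambda,\qquad\rho_0\le\rho\le R/C_0 .
\]
Summing over dyadic scales yields $E(\rho)\le C_1(\rho+\Lambda\log2\rho)$ for $1\le\rho\le R/C_0$, with $C_1$ independent of $i$. Choose $\rho_1$ so that $C_1\log2\rho\le\rho/2$ for $\rho\ge\rho_1$. Then $\Lambda\le E(\rho_1)+C_1+\Lambda/2$, so $\Lambda$ is bounded independently of $i$. Letting $i\to\infty$ and using \eqref{e:EN}, we conclude that
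\begin{equation}\label{e:linear}
E(r)+N(r)\lesssim r,\qquad r\ge1 .
\end{equation}

We may now let $R=R_i\to\infty$ in \eqref{e:mor2}, to obtain
\begin{equation}\label{e:mor3}
\int_{\rho S}e\lesssim\rho\,|D|\,w(0)+\rho\int_\rho^\infty\frac{N(r)}{r^3}\,dr,\qquad\rho\ge\rho_0 .
\end{equation}
If $S$ is disjoint from $\Gamma^-_{\theta_2}$, then $w(0)=0$, and the right side is bounded by \eqref{e:linear}. Since $\theta_2$ can be taken arbitrarily close to $\theta_\beta$, it follows that for every $\theta'>\theta_\beta$,
\begin{equation}\label{e:log}
\int_{\{\rho\le|X|\le2\rho\}\setminus\Gamma^-_{\theta'}}e\lesssim1,\qquad\rho\ge1 .
\end{equation}

Finally, given $\theta>\theta_\beta$, choose $\theta_2<\theta$, and let $S$ be the closure of $\{1\le|X|\le2\}\setminus\Gamma^-_\theta$. Then $\supp w$ is disjoint from $\Gamma^-_{\theta_2}$. By \eqref{e:whit}, and \eqref{e:log} with $\theta'=\theta_1$, every disc in the sum in \eqref{e:mor} has $\int_{4Q}e\lesssim1$. Lemma \ref{l:mean} gives $M(Q)\lesssim r_Q^{2/3}$, so the sum is $O(\rho^{-4/3})$ uniformly in $R$. Letting $R=R_i\to\infty$ in \eqref{e:mor} gives
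\[
\int_{\rho S}e\lesssim\rho^{-1/3},\qquad\rho\ge\rho_0 .
\]
Summing over dyadic scales proves the second bound in \eqref{e:main}.
\end{proof}

\section{Wave resistance}\label{s:drag}

Now that the energy outside the wedge is known to be finite, we can use a weight which depends only on $x$ inside the wedge.

\begin{proof}[Proof of Theorem \ref{t:drag}]
Let $0\le\varphi\in C_c^\infty((-\infty,0))$ be nonzero, and put $h(x)=\int_{-\infty}^x\varphi$. Choose $0\le\omega\in C_c^\infty(\R^2)$ equal to $1$ near the triangle $\Gamma^-_\theta\cap\{x\ge\min\supp\varphi\}$, and let $a_R=\varphi(x/R)\omega(X/R)$. Apply \eqref{e:mom} to $f=h(x/R)\omega(X/R)$. Since $h\nabla\omega$ vanishes on $\Gamma^-_\theta$, Theorem \ref{t:wedge} gives
\begin{equation}\label{e:flux}
\lim_{R\to\infty}\frac1R\int a_R\,j_1=D\int_\R\varphi .
\end{equation}
Moreover $\int a_Rn_1$ and $\int a_Rn_2$ are bounded, by Lemma \ref{l:null}, \eqref{e:MN}, and \eqref{e:linear}.

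By Lemma \ref{l:cone} with the angle $\pi/2$, for every positive $\delta<(2-3\sin\beta)/(4-\sin\beta)$ we have $\delta e-n\le j_1\le e$ outside a bounded set. With \eqref{e:flux}, this shows that $D\ge0$ and
\[
D\int_\R\varphi\le\liminf_{R\to\infty}\frac1R\int a_Re\le\limsup_{R\to\infty}\frac1R\int a_Re\le\frac{4-\sin\beta}{2-3\sin\beta}\,D\int_\R\varphi .
\]
Here $a_R$ may be replaced by $\varphi(x/R)\mathbf 1_{\Gamma^-_\theta}$, again by Theorem \ref{t:wedge}. Approximate $\mathbf 1_{[-1,-\varepsilon]}$ from above and below by functions $\varphi$, and note that $R^{-1}\int_{\mathcal T_{\varepsilon R}}e\lesssim\varepsilon$ for large $R$ by \eqref{e:linear}. Letting $\varepsilon\downarrow0$ gives \eqref{e:drag}.

By \eqref{e:en1} and the definition of $n_2$,
\[
j_1=k_1+2k_2+\tfrac12n_1-\tfrac54n_2+O(|\nabla\eta|\,e).
\]
If $\beta=0$, then \eqref{e:flux} therefore holds with $k_1+2k_2$ in place of $j_1$. The same approximation argument gives \eqref{e:havelock}.

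If the energy is finite, then $D=0$ by \eqref{e:drag}. Conversely, suppose $D=0$, and use \eqref{e:mor3} with $S=\{1\le|X|\le2\}$. By \eqref{e:linear} it gives $E(2\rho)-E(\rho)\lesssim1$. Hence $E(r)\lesssim\log2r$, and $N(r)\lesssim r^{1/2}$ by \eqref{e:EN}. A second use of \eqref{e:mor3} gives $E(2\rho)-E(\rho)\lesssim\rho^{-1/2}$, which is summable over dyadic scales.
\end{proof}

\section{Absence of solitary waves}\label{s:sol}

The next lemma is the deep water theorem of Lokharu and Nilsson \cite{ln}, in our regularity class. Its proof compares the multipliers $x\partial_x$ and $y\partial_y$.

\begin{lem}\label{l:finite}
A free flow with $\int e<\infty$ is trivial.
\end{lem}

\begin{proof}
Apply \eqref{e:mom} to $x\chi(|X|/R)$ and let $R\to\infty$. Since $j\in L^1$, this gives
\begin{equation}\label{e:xx}
\int(e-k_1)=0 .
\end{equation}

In the sense of distributions, $\psi_x\eta_y-\psi_y\eta_x=\partial_y(\eta\psi_x)-\partial_x(\eta\psi_y)$. So \eqref{e:green} with $V=T^y$ gives, for $f\in C_c^\infty(\R^2)$,
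\begin{equation}\label{e:ymom}
\int f_y\,(k_2-e+c\eta\psi_x)+\int f_x\,(k_{12}-c\eta\psi_y)=0 .
\end{equation}
Take $f=y\chi(y/R)\chi(x/R^4)$. As $R\to\infty$, we have $f_x\to0$ in both $L^\infty$ and $L^2$. Since $k_{12}\in L^1$ and $\eta\psi_y\in L^2$, the second integral tends to $0$. The function $a=f_y$ tends to $1$ pointwise and boundedly, and $|\nabla a|\lesssim1/R$.

To find the limit of $c\int a\eta\psi_x$, use the identity \eqref{e:i3} with $\tilde a=a\chi(z/R)$, and take $\lambda$ from Lemma \ref{l:poinc} for $Q=\{|X|<2R^4\}$. The energy is finite, so Lemma \ref{l:rep} and \eqref{e:MN} give $M(Q)\lesssim\log R$. By \eqref{e:p2} and Cauchy--Schwarz, the last two terms of \eqref{e:i3} are $O(R^{-1}(R\log R)^{1/2})$. Hence $c\int a\eta\psi_x\to\int k$, and \eqref{e:ymom} becomes
\[
\int(k_2-e+k)=0 .
\]
Adding \eqref{e:xx} gives $\int(2k_2+k_3)=0$. Thus $\phi_z\equiv0$, so $\nabla\phi$ is independent of $z$ and therefore vanishes. The second equation of \eqref{e:bc} then gives $\eta\equiv0$.
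\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rellich}]
The equations are preserved when $\eta$ and $\phi$ are replaced by $\eta(-x,y)$ and $-\phi(-x,y,z)$, so it is enough to consider the sign $+$. If the lower limit is zero, then \eqref{e:rad} holds with $\theta_0=\theta$. We have $D=0$ by Lemma \ref{l:mom}, so the energy is finite by Theorem \ref{t:drag}. The flow is then trivial by Lemma \ref{l:finite}.

For the last statement, either hypothesis implies $\int_{|X|<R}\eta^2=o(R)$. When $\eta\in L^4$, this follows from $\int_{L<|X|<R}\eta^2\lesssim R\,\|\eta\|_{L^4(|X|>L)}^2$ by taking $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:canal}]
Since $j$ is divergence free and periodic in $y$, the quantity $J=\ell^{-1}\int_0^\ell j_1\,dy$ is a.e. independent of $x$. For large $r$ and $x_0\in\{0,2r\}$, put
\[
a(X)=\chi\Big(\frac{x-x_0}r\Big)\,\frac1\ell\int_0^\ell\chi\Big(\frac{y-s}r\Big)\,ds .
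\]
Then $\int aj_1=Jr^2(\int_\R\chi)^2$. By Lemma \ref{l:null} and \eqref{e:MN},
\[
\Big|\int an_1\Big|+\Big|\int an_2\Big|\lesssim\frac{N(r)}r\lesssim r .
\]
First take $x_0=2r$. The inequality in \eqref{e:en1} and the decay of $\eta$ give $\int ae=o(r^2)$. Since $|j_1|\le e$, it follows that $J=0$.

Now take $x_0=0$, so that $a=1$ on $\{|X|<r/4\}$. By periodicity, \eqref{e:cone} holds a.e. in $\R^2$. Using it with $\theta=\pi/2$ gives
\[
\delta E(r/4)\le\int a\,(j_1+n)\lesssim\frac{N(r)}r .
\]
From $N(r)\lesssim r^2$ we get $E(r)\lesssim r$. Then $N(r)\lesssim r$ by \eqref{e:EN}, and so $E(r)\lesssim1$. A nonnegative function which is integrable and periodic in $y$ vanishes a.e., so the flow is trivial.
\end{proof}

\end{document}
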